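\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\newtheorem{THM}{Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\ind}{\mathbf{1}}

\title{Improved Circuit Lower Bounds via Small-Space Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of proving size lower bounds for explicit functions against Boolean circuits with arbitrary fan-in two gates and unrestricted depth. We prove two main results.
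\begin{enumerate}
\item A function in $\mathsf{P}$ requires circuits of size $4.65n$, even if the circuits are nondeterministic. The best published bound is $3.1n-o(n)$ (Li and Yang, STOC'22). Our bound also exceeds the bound of about $4.56n$ that we recall from recent unrefereed work.
\item Every cubic graph on $N$ vertices has cutwidth at most $0.1369N+O(1)$. The same bound follows for bisection width and pathwidth, where the best published coefficient is $1/6$ (Monien and Preis; Fomin and H{\o}ie).
\end{enumerate}
The first result follows from the second, using an idea from extractors for small-space sources: fixing an adaptively chosen state of a branching program exposes additive structure, on which an extractor cannot be constant.

For the second result, we color some edges with a Gaussian field and solve a minimum cut problem exactly on the small trees that remain. Submodularity shows that no cubic graph is worse for this procedure than the infinite cubic tree, where we can estimate its cost directly.
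\end{abstract}

\section{Introduction}

Almost every Boolean function on $n$ bits requires circuits of size $\Omega(2^n/n)$. For functions that can be computed in polynomial time, the known lower bounds are small multiples of $n$, and improving them is one of the oldest problems in complexity theory. We work in the following standard model.

\begin{definition}[Circuit]
A \emph{circuit} is a directed acyclic graph with one designated output node. Its sources are labeled by distinct variables. Every other node is a \emph{gate}, which has two incoming wires and computes an arbitrary function $\zo^2\to\zo$. The \emph{size} is the number of gates. A \emph{nondeterministic} circuit has variables $x_1,\dots,x_n$ and any number of additional guess variables. It \emph{accepts} $x$ if some setting of the guesses makes it output $1$.
\end{definition}

Blum \cite{Blu84} proved a lower bound of $3n-o(n)$ in 1984. Three decades later, Find, Golovnev, Hirsch and Kulikov \cite{FGHK16} reached $(3+1/86)n-o(n)$, and Li and Yang \cite{LY22} then reached $3.1n-o(n)$. This is the record reported in the September 2026 paper of Golovnev and Gurumukhani \cite{GG26}. Two routes to larger constants have been proposed. Good enough dispersers for quadratic varieties would give $3.11n$ \cite{GK16}, and nearly maximal lower bounds for depth-three circuits of bottom fan-in $16$ would give $3.9n$ \cite{GKW21}. A bound of $5n-o(n)$ is known when XOR gates and their negations are forbidden \cite{IM02}.

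\paragraph{Small-space sources}
We approach this problem through \emph{small-space sources}, which are distributions generated by a random walk on a narrow branching program \cite{KRVZ06}. Once the state in some layer is fixed, the bits produced before and after that layer are independent. Chattopadhyay and Goodman \cite{CG21}, building on \cite{CL16}, chose the layers to fix \emph{adaptively}. They observed that the resulting independent pieces form an additively structured source no matter where the cuts fall, so that a single extractor handles every outcome. Their target was affine sources. Chattopadhyay and Liao \cite{CL22} sharpened the reduction by using sums of two independent sources as the target.

In this paper, we apply this idea to the set of inputs accepted by a small circuit.

\subsection{Summary of our results}

\subsubsection{Lower bounds for unrestricted circuits}

Our first theorem goes past both of the conditional bounds above, without any assumption.

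\begin{THM}\label{thm:main}
There is a polynomial-time computable family $f_n:\zo^n\to\zo$ such that, for all sufficiently large $n$, every circuit computing $f_n$ has at least $4.65n$ gates. The same holds for nondeterministic circuits.
\end{THM}

The function $f_n$ is one output bit of the sumset extractor of \cite{CL22}. Call $F\subseteq\mathbb{F}_2^n$ \emph{$K$-sumset-free} if it contains no set $A+B$ with $|A|,|B|\geq K$. Theorem~\ref{thm:main} follows from a structural result, which says that a small circuit cannot accept a large set of this kind.

\begin{THM}\label{thm:structure}
Let $K\geq2$. If a nondeterministic circuit of size $s$ accepts a nonempty $K$-sumset-free set $F\subseteq\zo^n$, then
\[
\log|F|\leq 0.2738\cdot\max\{s-n,0\}+O(\log K+\log(n+s)).
\]
\end{THM}

\subsubsection{Narrow layouts of cubic graphs}

The constant in Theorem~\ref{thm:structure} comes from graph theory. The \emph{cutwidth} of a graph is the least $w$ for which the vertices can be ordered so that at most $w$ edges leave each prefix.

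\begin{THM}\label{thm:cubic}
Every cubic multigraph on $N$ vertices has cutwidth at most $0.1369N+O(1)$.
\end{THM}

Cutwidth is an upper bound on both bisection width and pathwidth. Theorem~\ref{thm:cubic} therefore improves the bounds of $(1/6+o(1))N$ on these parameters due to Monien and Preis \cite{MP06} and Fomin and H{\o}ie \cite{FH06}. It is also below the bisection bound of about $0.1398N$ that Lichev and Mitsche \cite{LM23} give for \emph{random} cubic graphs.

\subsubsection{Relation to earlier work}

Dispersers have served as hard functions for circuits since \cite{DK11}. Sumset extractors and dispersers were used against branching programs in \cite{CL23}, and against local computation in \cite{GG26}. The Gaussian field we use is the edge version of the Gaussian wave of \cite{CGHV15}, which Lyons \cite{Lyo17} and Lichev and Mitsche \cite{LM23} used for bisections.

The closest work is unrefereed. We recall notes and a Lean formalization from 2026, which we associate with Ryan Williams and Samuel Schlesinger. As we remember them, they obtain $(4-o(1))n$ by combining the cutwidth of cubic graphs with a rectangle-counting argument. They then raise the coefficient to
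\[
1+\frac{\pi}{3\arccos((1+2\sqrt2)/4)}\approx4.5625
\]
by thresholding Gaussian scores on edges. We have not been able to consult this work, so both the attribution and the details are from memory. We claim no priority for the reductions in Sections~\ref{sec:networks} and~\ref{sec:sumsets}, or for the use of Gaussian edge scores, and we prove what we need about them.

Our contribution is the step beyond thresholding. We give a comparison argument that transfers \emph{nonlinear} local optimization from the infinite tree to every cubic graph, and we analyze that optimization. This lowers the cutwidth coefficient from about $0.14035$ to $0.1369$, and raises the circuit bound from about $4.56n$ to $4.65n$.

\section{Overview of Techniques}

\subsection{Lower bounds for unrestricted circuits}

Forget the directions of the wires in a circuit, and replace large fan-outs by trees of copying nodes. The result is a graph of maximum degree three, with one bit on each edge and one constraint at each vertex. After pendant trees are removed and paths are shortened, at most about $2(s-n)$ vertices remain. By Theorem~\ref{thm:cubic}, the constraints can be checked one at a time while remembering only $w\approx0.2738(s-n)$ bits. For a deterministic circuit, this says that a random accepted input is a small-space source, once its coordinates are reordered.

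Now follow an accepted input through this computation, and stop at the first state that at least $K$ different prefixes can reach. The prefixes and suffixes through a state form a sumset. If the accepted set is $K$-sumset-free, then fewer than $K$ suffixes can follow this state, and fewer than $K$ prefixes reach the previous one. So these two states nearly determine the input. Accepting a constant fraction of all inputs then forces $w\geq n-o(n)$.

\subsection{Narrow layouts of cubic graphs}

Suppose each edge of a cubic graph is colored by the sign of a Gaussian score, and each vertex takes the majority color of its edges. The resulting cut has at most one edge for each vertex that sees both colors. On the infinite cubic tree, a suitable field makes the density of such vertices about $0.14035$.

This coloring is not locally optimal, and recoloring some edges improves it. The difficulty is that the chance of finding an improvement depends on the joint distribution of several scores, which short cycles can distort.

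\paragraph{Comparison with the tree}
We split a spanning tree into small \emph{cells}, keep the Gaussian colors only on edges that are not internal to a cell, and find the best cut inside each cell. The cost of a cell is a submodular function of the colors around it. Its expectation can therefore only decrease when correlations increase. We construct scores on the given graph whose correlations are all at least those on the tree. After this, we may analyze any convenient recoloring rule on the tree alone. Submodularity also shows that zero is the worst threshold, and that the optimal cuts for different thresholds are nested. This turns the cuts into an ordering.

\paragraph{Organization}
Section~\ref{sec:prelims} collects preliminaries. Section~\ref{sec:cubic} proves Theorem~\ref{thm:cubic}. Section~\ref{sec:networks} converts circuits into narrow networks. Section~\ref{sec:sumsets} finds sumsets in these networks and proves Theorems~\ref{thm:main} and~\ref{thm:structure}. Section~\ref{sec:future} lists open problems.

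\section{Preliminaries}\label{sec:prelims}

\paragraph{General notation}
Logarithms are in base two. Multigraphs may have loops and parallel edges, and a loop contributes two to the degree. For a set $A$ of vertices, $\cut(A)$ counts the edges with exactly one end in $A$. A set function $\Phi$ is \emph{submodular} if $\Phi(S\cap S')+\Phi(S\cup S')\leq\Phi(S)+\Phi(S')$, and \emph{symmetric} if it is unchanged by complementation. Cut functions have both properties.

We write $\T$ for the infinite cubic tree. Distances between edges are measured in the line graph. Every connected cubic multigraph $H$ has a covering map $\T\to H$, and any two lifts of an edge are related by an automorphism of $\T$ that commutes with this map.

\paragraph{Extractors}
An $(n,k)$-source is a distribution on $\zo^n$ that gives each point probability at most $2^{-k}$. We use the following result.

\begin{theorem}[{\cite[Theorem 1]{CL22}}]\label{thm:CL}
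There is a constant $C$ such that for every $k\geq\log^Cn$ there is a polynomial-time computable $\Ext:\zo^n\to\zo^m$, with $m=k^{\Omega(1)}$, such that $\Ext(\X_1+\X_2)$ is $n^{-\Omega(1)}$-close to uniform for all independent $(n,k)$-sources $\X_1,\X_2$.
\end{theorem}

\paragraph{Gaussian vectors}
All Gaussian variables have mean zero. A \emph{correlation matrix} is a positive semidefinite matrix with unit diagonal. We will need a classical formula of Sheppard.

\begin{fact}\label{fact:sheppard}
Two jointly Gaussian variables with correlation $\rho$ have opposite signs with probability $\arccos(\rho)/\pi$.
\end{fact}

Part (a) of the next lemma is a known form of Slepian's inequality \cite{Sle62,MS00}. We prove both parts, since they come from the same calculation.

\begin{lemma}\label{lem:comparison}
Let $\Phi$ be a symmetric submodular function on subsets of $[k]$. For a correlation matrix $C$ and $\tau\in\R$, let $\Psi(C,\tau):=\E[\Phi(\{i:\Z_i>\tau\})]$, where $\Z$ is Gaussian with covariance $C$. Then $\Psi$ is continuous in $C$, and:
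\begin{enumerate}
\item[(a)] $\Psi(C,\tau)\leq\Psi(C',\tau)$ whenever $C\geq C'$ entrywise;
\item[(b)] $\Psi(C,\tau)\leq\Psi(C,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Continuity holds because each event $\Z_i=\tau$ has probability zero. By mixing the matrices with a small multiple of the identity, we may assume that they are positive definite.

For any positive definite $C$, let $G(C,\mu):=\E[\Phi(\{i:\Z_i+\mu_i>0\})]$. This function is smooth. Write $\partial_i$ for the derivative in $\mu_i$. For each fixed value of $\Z$, the expression inside the expectation is submodular in $\mu$ with respect to coordinatewise minimum and maximum. Hence $\partial_i\partial_jG\leq0$ for $i\neq j$. The heat equation for the Gaussian density gives, for symmetric $\Delta$,
\[
\frac{d}{dt}G(C+t\Delta,\mu)=\frac12\sum_{i,j}\Delta_{ij}\,\partial_i\partial_jG(C+t\Delta,\mu).
\]
Part (a) follows by moving from $C'$ to $C$, since $C-C'$ is nonnegative and has zero diagonal.

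For (b), note that $G(t^2C,t\mu)=G(C,\mu)$ for all $t>0$. Differentiating at $t=1$ gives
\[
\sum_{i,j}C_{ij}\,\partial_i\partial_jG+\sum_i\mu_i\,\partial_iG=0.
\]
Let $g(\tau):=\Psi(C,\tau)=G(C,(-\tau,\dots,-\tau))$. It follows that
\[
g''(\tau)+\tau g'(\tau)=\sum_{i\neq j}(1-C_{ij})\,\partial_i\partial_jG\leq0.
\]
So $e^{\tau^2/2}g'(\tau)$ is nonincreasing. Since $\Phi$ is symmetric, $g$ is even and $g'(0)=0$. Thus $g$ is largest at zero.
\end{proof}

\section{Narrow layouts via Gaussian fields and local minimum cuts}\label{sec:cubic}

In this section we prove Theorem~\ref{thm:cubic}. We first define the field and the cells, and state the main estimate on the tree. We then prove that estimate, and finally transfer it to arbitrary cubic graphs.

\subsection{A Gaussian field on the cubic tree}

Fix a radius $R$. For each edge $e$ of $\T$, define a nonnegative vector $f_e$, indexed by the edges of $\T$, by
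\[
f_e(z):=\begin{cases}2^{-\operatorname{dist}(e,z)/2}/\sqrt{2R+1}&\text{if }\operatorname{dist}(e,z)\leq R,\\0&\text{otherwise.}\end{cases}
\]
There are $2^{k+1}$ edges at each distance $k\geq1$ from $e$, so $f_e$ is a unit vector.

\begin{lemma}\label{lem:limit}
If $\operatorname{dist}(e,e')=j$, then $\langle f_e,f_{e'}\rangle\to\rho_j:=2^{-j/2}(1+j/\sqrt8)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Assume $j\geq1$, and omit the normalizing factor $2R+1$. Consider the path that starts with $e$ and ends with $e'$. Beyond each of its two ends, level $k\geq1$ has $2^k$ edges, at distances $k$ and $k+j$ from our two edges. Each such level contributes $2^{-j/2}$.

A side branch leaves each of the $j$ inner vertices of the path. Level $k\geq0$ of a side branch has $2^k$ edges, whose distances from $e$ and $e'$ sum to $j+1+2k$. Each such level contributes $2^{-(j+1)/2}$.

In every branch, $R-O(j)$ levels lie in both supports, and the path itself contributes $O(j)$. Dividing by $2R+1$ gives the limit $2^{-j/2}(2+j/\sqrt2)/2$.
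\end{proof}

Limits of Gram matrices are positive semidefinite. So there is a Gaussian field $(\Y_e)$ on the edges of $\T$ with correlation $\rho_j$ at distance $j$. We will use the constants
\[
\rho_1=\frac{1+2\sqrt2}{4},\qquad\rho_2=\frac{2+\sqrt2}{4},\qquad\lambda:=4\rho_1,\qquad p_j:=\frac{\arccos\rho_j}{\pi}.
\]
Numerically, $p_1>0.09356$ and $p_2<0.17445$. If $a,b,c,d$ are the four edges adjacent to $e$, then almost surely
\begin{equation}\label{eq:eigen}
\Y_a+\Y_b+\Y_c+\Y_d=\lambda\Y_e.
\end{equation}
Indeed, the difference of the two sides has variance $4+4\rho_1+8\rho_2-16\rho_1^2=0$.

\subsection{Main lemma about cells}

\begin{definition}[Cell]
A \emph{cell} is a finite subtree $Q$ of $\T$. Its \emph{terminals} are the edges of $\T$ with exactly one end in $Q$. For a set $S$ of terminals and a set $A$ of vertices of $Q$, let $\cut_Q(A,S)$ count
\begin{itemize}
\item the edges of $Q$ with exactly one end in $A$, and
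\item the terminals $e$, with end $v\in Q$, for which exactly one of $e\in S$ and $v\in A$ holds.
\end{itemize}
The \emph{cost} of $S$ is $\Phi_Q(S):=\min_A\cut_Q(A,S)$.
\end{definition}

\begin{lemma}\label{lem:submodular}
The function $\Phi_Q$ is symmetric and submodular. For each $S$ there is a unique inclusion-minimal minimizer $A_Q(S)$, and $S\subseteq S'$ implies $A_Q(S)\subseteq A_Q(S')$.
\end{lemma}

\begin{proof}
The function $\cut_Q$ is the cut function of $Q$ with one leaf added for each terminal. This gives symmetry, as well as
\[
\cut_Q(A\cap A',S\cap S')+\cut_Q(A\cup A',S\cup S')\leq\cut_Q(A,S)+\cut_Q(A',S').
\]
Taking $A,A'$ to be minimizers for $S,S'$ proves that $\Phi_Q$ is submodular. If $S\subseteq S'$, the same inequality shows that $A\cap A'$ is a minimizer for $S$. The remaining claims follow.
\end{proof}

\begin{lemma}[Main cell lemma]\label{lem:cell}
For every cell $Q$ with $q$ vertices,
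\[
\E\big[\Phi_Q(\{\text{terminals }e:\Y_e>0\})\big]\leq0.13682\,q+1.
\]
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:cell}}

Color every edge of $\T$ by the sign of its score. Call a vertex \emph{mixed} if its three edges do not all have the same color. A mixed vertex has exactly two pairs of differently colored edges. By Fact~\ref{fact:sheppard}, each vertex is mixed with probability $3p_1/2$.

We will improve this coloring by flipping certain edges. An edge $e=uv$ is \emph{loose}, with \emph{tail} $u$ and \emph{head} $v$, if
\begin{itemize}
\item both other edges at $u$ have the color opposite to $e$, and
\item the two other edges at $v$ have different colors.
\end{itemize}
An ordered pair $(e,f)$ of adjacent edges is a \emph{conflict} if both edges are loose and the head of $e$ is the tail of $f$.

\begin{lemma}\label{lem:flip}
Suppose $Q$ has $M$ mixed vertices, and its edges include $\ell$ loose edges and $b$ conflicts. Then the cost of the set of positive terminals is at most $M-\ell+b$.
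\end{lemma}

\begin{proof}
Start with the loose edges of $Q$, and discard the first edge of every conflict in $Q$. Flip the colors of the remaining ones, of which there are at least $\ell-b$. Both ends of a loose edge are mixed, so no vertex becomes newly mixed.

Let $f$ be a flipped edge with tail $v$. The other two edges at $v$ agree with each other, so neither has tail $v$. If one of them is a loose edge of $Q$ with head $v$, then it forms a conflict with $f$ and was discarded. So $f$ is the only flipped edge at $v$, and $v$ is no longer mixed. Distinct flipped edges have distinct tails, so at most $M-\ell+b$ mixed vertices remain.

No terminal has changed color. Give each vertex of $Q$ the majority color of its edges, and let $A$ be the set of positive vertices. Every edge counted by $\cut_Q$ disagrees with one of its ends in $Q$. Only mixed vertices disagree with an edge, and each disagrees with exactly one.
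\end{proof}

It remains to show that loose edges are common and conflicts are rare.

\begin{lemma}\label{lem:loose}
Each edge is loose with probability at least $2p_1-p_2-0.0087$.
\end{lemma}

\begin{proof}
Let $e=uv$. Let $a,b$ be the other edges at $u$, and $c,d$ the other edges at $v$. In the next two displays, equalities between edges refer to their colors. By \eqref{eq:eigen}, almost surely $a,b,c,d$ are not all opposite to $e$. Checking cases gives
\[
\ind[u\text{ mixed}]+\ind[v\text{ mixed}]=\ind[a\neq b]+\ind[c\neq d]+\ind[a=b\neq c=d]+\ind[e\text{ loose}].
\]
The first three terms on the right sum to
\[
\tfrac12\big(\ind[a\neq b]+\ind[c\neq d]\big)+\tfrac14\sum_{i\in\{a,b\},\,j\in\{c,d\}}\ind[i\neq j]+\tfrac12\ind[a\neq b,\ c\neq d].
\]
Let $P$ be the probability of the last event. Taking expectations, we find that $e$ is loose with probability $2p_1-p_2-P/2$. We must show that $P\leq0.0174$.

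Normalize $\Y_a+\Y_b$, $\Y_c+\Y_d$, $\Y_a-\Y_b$ and $\Y_c-\Y_d$ to have variance one, and call the results $m,m',r,r'$. The variables $r$ and $r'$ are independent of each other and of $(m,m')$. The correlation between $m$ and $m'$ is $\kappa:=2\rho_2/(1+\rho_1)$. Put
\[
D:=1-\kappa^2=0.23916\ldots,\qquad t^2:=\frac{1-\rho_1}{1+\rho_1}=0.021916\ldots,\qquad t>0.
\]
Then $P=\Pr[|m/r|<t,\ |m'/r'|<t]$. Writing $\alpha_x:=1+x^2/D$, the joint density of these two ratios at $(x,y)$ is
\begin{align*}
h(x,y)&=\frac1{4\pi^2\sqrt D}\iint_{\R^2}|rr'|\exp\Big(-\frac{\alpha_xr^2+\alpha_yr'^2}{2}+\frac{\kappa xy}{D}rr'\Big)\,dr\,dr'\\
&=\frac1{\pi^2\sqrt D\,\alpha_x\alpha_y}\int_0^\infty\!\!\int_0^\infty rr'e^{-(r^2+r'^2)/2}\cosh(\eta rr')\,dr\,dr',
\end{align*}
where $\eta:=\kappa xy/(D\sqrt{\alpha_x\alpha_y})$. For $|x|,|y|<t$ we have $|\eta|\leq t^2/(D+t^2)<0.084$. Expand the hyperbolic cosine and use $\int_0^\infty r^{2k+1}e^{-r^2/2}dr=2^kk!$. The last double integral equals
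\[
\sum_{k\geq0}\frac{(4\eta^2)^k}{\binom{2k}{k}}\leq\sum_{k\geq0}(2\eta^2)^k\leq\frac1{0.98588}.
\]
Finally, $\int_{-t}^tdx/\alpha_x=2\sqrt D\arctan(t/\sqrt D)$. Since $\sqrt D<0.48905$ and $\arctan(t/\sqrt D)<0.29397$, we obtain
\[
P\leq\frac{4\cdot0.48905\cdot0.29397^2}{0.98588\,\pi^2}<0.0174.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:conflict}
Each ordered pair of adjacent edges is a conflict with probability at most $0.00015$.
\end{lemma}

\begin{proof}
Let $e=uv$ and $f=vw$, and let $g$ be the third edge at $v$. Let $a,b$ be the other edges at $u$, and $c,d$ the other edges at $w$. By symmetry, we may require $\Y_e>0$ and double the resulting probability. A conflict then means that $\Y_g>0$, that $\Y_f,\Y_a,\Y_b<0$, and that $\Y_c,\Y_d$ have opposite signs.

Condition on $(\Y_e,\Y_f,\Y_g)=(x,-y,z)$, where $x,y,z>0$. By \eqref{eq:eigen},
\[
-(\Y_a+\Y_b)=L_1:=z-y-\lambda x,\qquad-(\Y_c+\Y_d)=L_2:=z+x+\lambda y.
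\]
The remaining conditions are $|\Y_a-\Y_b|<L_1$ and $|\Y_c-\Y_d|>L_2$. In particular, we need $L_1>0$. These two differences are independent of each other and of the conditioning, and each has variance $\sigma^2:=2-2\rho_1$. Bound the first probability using the maximum of the density, and the second using the standard Gaussian tail estimate. Their product is at most
\begin{equation}\label{eq:conditional}
\frac2\pi\cdot\frac{L_1}{L_2}\cdot e^{-L_2^2/(2\sigma^2)}.
\end{equation}

Next we bound the density of $(\Y_e,\Y_f,\Y_g)$. At the origin it equals
\[
\frac{1}{(2\pi)^{3/2}(1-\rho_1)\sqrt{1+2\rho_1}}<0.87.
\]
The variable $\Y_g-(\Y_e+\Y_f)/2$ has variance $3\sigma^2/4$, and under our conditioning its value is $L_3:=z-(x-y)/2$. For any positive definite $C$, Cauchy--Schwarz gives $\xi^\top C^{-1}\xi\geq\langle\xi,\zeta\rangle^2/(\zeta^\top C\zeta)$. Hence the density at $(x,-y,z)$ is at most
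\begin{equation}\label{eq:density}
0.87\,e^{-2L_3^2/(3\sigma^2)}.
\end{equation}

Use $(L_1,x,y)\in(0,\infty)^3$ as coordinates; the Jacobian is one. We have $L_2=L_1+(\lambda+1)(x+y)$ and $L_3=L_1+(\lambda-\frac12)x+\frac32y$. Define
\[
L:=\frac{3L_2+4L_3}{7}=L_1+\Big(\lambda+\frac17\Big)x+\frac{3\lambda+9}{7}\,y.
\]
Then $L\leq L_2$, and $3L_2^2+4L_3^2\geq7L^2$ by convexity. The coefficients of $x$ and $y$ in $L$ have product greater than $11.6$. Also, the integral of one coordinate over the positive triples with sum at most $L$ is $L^4/24$, which has derivative $L^3/6$. Multiplying \eqref{eq:conditional} by \eqref{eq:density} and integrating, we find that the probability of a conflict is at most
\[
2\cdot\frac2\pi\cdot\frac{0.87}{11.6}\int_0^\infty\frac{L^2}{6}e^{-7L^2/(6\sigma^2)}\,dL
=\frac4\pi\cdot\frac{0.87}{11.6}\cdot\frac{\sqrt\pi}{24}\Big(\frac67\Big)^{3/2}\sigma^3.
\]
Since $\sigma=1-1/\sqrt2$, we have $\sigma^3<0.0252$, and this is less than $0.00015$.
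\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cell}]
The cell has $q-1$ edges. A vertex of degree $\delta\in\{1,2,3\}$ in $Q$ gives $\delta(\delta-1)\leq3(\delta-1)$ ordered pairs of adjacent edges, so there are at most $3q$ such pairs. By Lemmas~\ref{lem:flip}, \ref{lem:loose} and~\ref{lem:conflict}, the expected cost is at most
\[
\tfrac32p_1q-(2p_1-p_2-0.0087)(q-1)+0.00045\,q\leq\big(p_2-\tfrac12p_1+0.00915\big)q+1.
\]
The coefficient of $q$ is at most $0.17445-0.04678+0.00915=0.13682$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cubic}}

We now move from the tree to a connected cubic multigraph $H$, with covering map $\varpi:\T\to H$. The first step is to build scores on $H$ that are at least as correlated as those on $\T$.

\begin{lemma}\label{lem:push}
For every $R$ there is a Gaussian field $(\X_e)$ with unit variances on the edges of $H$ such that
\[
\E[\X_{\varpi(e)}\X_{\varpi(e')}]\geq\langle f_e,f_{e'}\rangle\qquad\text{for all edges }e,e'\text{ of }\T.
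\]
Moreover, two sets of edges of $H$ at distance more than $2R$ have independent scores.
\end{lemma}

\begin{proof}
For an edge $e$ of $\T$ and an edge $z$ of $H$, let
\[
F_{\varpi(e)}(z):=\Big(\sum_{\tilde z\in\varpi^{-1}(z)}f_e(\tilde z)^2\Big)^{1/2}.
\]
The right side does not depend on the choice of the lift $e$. The vector $F_{\varpi(e)}$ has norm one and is supported within distance $R$ of $\varpi(e)$. Applying Cauchy--Schwarz on each fiber gives $\langle F_{\varpi(e)},F_{\varpi(e')}\rangle\geq\langle f_e,f_{e'}\rangle$. Let $\X_{\varpi(e)}$ be the inner product of $F_{\varpi(e)}$ with a vector of independent standard Gaussians.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Components can be laid out one after another, and bounded components are covered by the $O(1)$ term. So assume that $H$ is connected and $N$ is large. Fix $k:=10^6$.

\paragraph{Cells.}
Root a spanning tree of $H$ at a leaf, so that each vertex has at most two children. Repeatedly detach a lowest rooted subtree with at least $k$ vertices. This partitions the vertices into at most $N/k+1$ trees, each with at most $2k$ vertices.

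Lift each of these trees to a cell $Q$ in $\T$, and identify its vertices with their images. An edge of $H$ that belongs to none of the trees is the image of exactly two terminals, one for each of its ends. These may be terminals of the same cell.

\paragraph{Cuts.}
Take the field from Lemma~\ref{lem:push}. For a threshold $\tau$, let $S_Q(\tau)$ be the set of terminals $e$ of $Q$ with $\X_{\varpi(e)}>\tau$, and define
\[
A(\tau):=\bigcup_QA_Q(S_Q(\tau)).
\]
By Lemma~\ref{lem:submodular}, these sets grow as $\tau$ decreases. The set $A(+\infty)$ is empty, and $A(-\infty)$ contains every vertex.

Suppose an edge outside the trees has exactly one end in $A(\tau)$. Its two terminals have the same score, so one of them is counted in the cost of its cell. Therefore
\[
\cut(A(\tau))\leq W(\tau):=\sum_Q\Phi_Q(S_Q(\tau)).
\]

\paragraph{Expected cost.}
By Lemma~\ref{lem:comparison}(b), the expected cost of a cell is largest at $\tau=0$. By Lemma~\ref{lem:comparison}(a) and Lemma~\ref{lem:push}, this is at most its expected cost at threshold zero under the covariance $\langle f_e,f_{e'}\rangle$.

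There are finitely many shapes of cells with at most $2k$ vertices. By Lemma~\ref{lem:limit} and continuity, we can choose a constant $R$, independent of $H$, so that for each shape this cost is within $1$ of the expected cost under $\Y$. Lemma~\ref{lem:cell} now gives, for every $\tau$,
\[
\E[W(\tau)]\leq0.13682N+2(N/k+1).
\]

\paragraph{The ordering.}
Let $J:=k^2$. Choose thresholds $+\infty=\tau_0>\tau_1>\dots>\tau_J=-\infty$ that divide the standard Gaussian distribution into $J$ equally likely intervals.

Each $W(\tau_j)$ is a sum of $O(N)$ bounded variables, each independent of all but $O(1)$ of the others. So its variance is $O(N)$. The same is true of the number of edge scores in each interval, whose mean is $3N/(2J)$. By Chebyshev's inequality and a union bound, for large $N$ there is an outcome such that
\begin{itemize}
\item $W(\tau_j)\leq0.13682N+3N/k$ for every $j$, and
\item every interval contains at most $2N/J$ edge scores.
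\end{itemize}
Each score affects at most two cells, so $|A(\tau_{j+1})\setminus A(\tau_j)|\leq2\cdot2k\cdot2N/J=8N/k$.

Order the vertices so that every $A(\tau_j)$ is a prefix. Each prefix differs from some $A(\tau_j)$ in at most $8N/k$ vertices. The number of edges leaving it is therefore at most
\[
0.13682N+3N/k+24N/k<0.1369N.\qedhere
\]
\end{proof}

\section{A reduction from circuits to narrow networks}\label{sec:networks}

In this section we show that a small circuit can be checked with little memory. We use the following intermediate model.

\begin{definition}[Network]
A \emph{network} on $x_1,\dots,x_n$ is a multigraph of maximum degree three. Each variable is attached to one vertex, and each vertex holds at most one variable. Every vertex has a constraint on the bits assigned to its incident edges and on its variable, if it holds one. The network \emph{accepts} $x$ if some assignment of bits to the edges satisfies all the constraints.
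\end{definition}

\begin{lemma}\label{lem:network}
Suppose a nondeterministic circuit has size $s$, and exactly $n'$ of the variables $x_1,\dots,x_n$ have a path to its output. Then the same set is accepted by a network with $O(n+s)$ vertices and cutwidth at most
\[
0.2738\cdot\max\{s-n',0\}+O(\log(n+s)).
\]
\end{lemma}

We first extend Theorem~\ref{thm:cubic} to graphs that have vertices of smaller degree.

\begin{lemma}\label{lem:subcubic}
A connected multigraph with $V\geq2$ vertices, $E$ edges and maximum degree three has cutwidth at most $0.2738\cdot\max\{E-V,0\}+O(\log V)$.
\end{lemma}

\begin{proof}
A tree of maximum degree three has cutwidth $O(\log V)$. Indeed, it has a vertex whose removal leaves components of at most half the size. Lay out these components recursively, one after another, and put that vertex last. Each level of the recursion adds at most three to the width.

If the graph is not a tree, repeatedly delete vertices of degree one. This preserves $E-V$ and leaves a connected \emph{core} of minimum degree at least two. If the core is a cycle, its cutwidth is at most two. Otherwise it is a subdivision of a cubic multigraph $H$, which has $2(E-V)$ vertices by counting degrees.

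In the latter case, order $H$ using Theorem~\ref{thm:cubic}. Insert the inner vertices of each subdivided edge, in path order, directly after its earlier end. A subdivided edge that is not a loop crosses each gap at most once, and only between the positions of its ends. Subdivided loops occupy disjoint intervals. So the width increases by at most two.

The deleted vertices form trees, each joined to the core by a single edge. Insert the layout of each tree directly after the core vertex to which it is joined. These blocks are disjoint, so the width increases by $O(\log V)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:network}]
Delete every node that has no path to the output. Suppose $s'\leq s$ gates and $m'$ guess variables remain; note that $m'\leq2s+1$. The underlying graph is connected, and it has $2s'$ edges and $s'+n'+m'$ vertices.

For each node with fan-out $\varphi\geq2$, replace its outgoing wires by a binary tree with $\varphi-1$ new \emph{copy} vertices. This adds equally many vertices and edges. The resulting graph has maximum degree three and satisfies $E-V\leq s-n'$.

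The constraints are as follows. A copy vertex requires its edges to be equal. A gate requires its outgoing edge to carry the value that it computes. The vertex of $x_i$ requires its edge to carry $x_i$, and the vertex of a guess variable allows either value. The output node requires its value to be $1$. Finally, attach each deleted $x_i$ to an isolated vertex with no constraint. This network accepts the same inputs as the circuit, and Lemma~\ref{lem:subcubic} bounds its cutwidth.
\end{proof}

\section{A reduction from narrow networks to sumsets}\label{sec:sumsets}

We now carry out the adaptive fixing. The argument is a counting version of the reductions for small-space sources in \cite{CG21,CL22}. Because every vertex has bounded degree, two consecutive states cost only three more bits to describe than one.

\begin{lemma}\label{lem:fixing}
Let $K\geq2$. If a network with $V$ vertices and cutwidth $w$ accepts a $K$-sumset-free set $F$, then $|F|\leq V\cdot2^{w+4}\cdot K^2$.
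\end{lemma}

\begin{proof}
Assume $|F|\geq K$, since otherwise there is nothing to prove. Fix an ordering $v_1,\dots,v_V$ of width $w$. A \emph{state at time $t$} is an assignment $\sigma$ to the edges leaving $\{v_1,\dots,v_t\}$.

Let $P_t(\sigma)$ be the set of assignments to the variables at $v_1,\dots,v_t$ for which the constraints at these vertices can be satisfied consistently with $\sigma$. Define $Q_t(\sigma)$ in the same way for the remaining vertices. The two sides share only the edges fixed by $\sigma$, so $P_t(\sigma)\times Q_t(\sigma)\subseteq F$. After padding both factors with zeros, this product is a sumset. Hence
\begin{equation}\label{eq:small}
\min\{|P_t(\sigma)|,|Q_t(\sigma)|\}<K\qquad\text{for all }t,\sigma.
\end{equation}

For each $x\in F$, choose a satisfying assignment to the edges, and let $\sigma_0,\dots,\sigma_V$ be its states. We have $|P_0(\sigma_0)|=1$ and $P_V(\sigma_V)=F$. So there is a first time $t\geq1$ with $|P_t(\sigma_t)|\geq K$. At this time $|P_{t-1}(\sigma_{t-1})|<K$, and $|Q_t(\sigma_t)|<K$ by \eqref{eq:small}.

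The input $x$ is determined by the following data: the time $t$; the state $\sigma_{t-1}$; the bits on the at most three edges at $v_t$, which then determine $\sigma_t$; the variable at $v_t$, if there is one; an element of $P_{t-1}(\sigma_{t-1})$; and an element of $Q_t(\sigma_t)$. There are at most $V\cdot2^w\cdot8\cdot2\cdot K^2$ possibilities.
\end{proof}

Our two remaining theorems now follow.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $n'$ be as in Lemma~\ref{lem:network}. Since $F$ is nonempty, it contains a subcube of dimension $n-n'$. A subcube of dimension $2\lceil\log K\rceil$ is a sum of two sets of size at least $K$, so $n-n'<2\lceil\log K\rceil$. By Lemma~\ref{lem:network}, $F$ is accepted by a network with $O(n+s)$ vertices and cutwidth
\[
w\leq0.2738\cdot\max\{s-n,0\}+O(\log K+\log(n+s)).
\]
Apply Lemma~\ref{lem:fixing} and take logarithms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
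Let $k:=\lceil\log^Cn\rceil$, and let $f_n$ be the first output bit of the extractor in Theorem~\ref{thm:CL}. For large $n$, its error is less than $1/4$. Put $F:=f_n^{-1}(1)$.

The uniform distribution is a sum of two independent $(n,k)$-sources, so $|F|\geq2^{n-2}$. Also, $F$ is $2^k$-sumset-free. Otherwise $f_n$ would be constant on the sum of independent uniform samples from two sets of size at least $2^k$.

If a nondeterministic circuit of size $s\leq4.65n$ accepted $F$, then Theorem~\ref{thm:structure} would give
\[
n-2\leq0.2738\cdot3.65\,n+O(\log^Cn+\log n)<0.9994\,n+o(n).
\]
This is false for all sufficiently large $n$.
\end{proof}

\begin{remark}\label{rem:barrier}
A cutwidth bound of $cN+o(N)$ for cubic graphs gives a circuit lower bound of $(1+\frac1{2c}-o(1))n$ by the same proof. Random cubic graphs have bisection width at least $0.103N$ with high probability \cite{LM23}. Improving Theorem~\ref{thm:cubic} alone therefore cannot give a bound beyond $5.86n$.
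\end{remark}

\section{Future directions}\label{sec:future}

We proved a lower bound of $4.65n$ by combining adaptive fixing of states with narrower layouts of cubic graphs. The bound is still linear, and by Remark~\ref{rem:barrier} a superlinear bound needs a different method. Three closer questions remain.

\begin{problem}
\emph{Reaching $5n$:} Does every cubic graph on $N$ vertices have cutwidth at most $(1/8+o(1))N$?
\end{problem}

\begin{problem}
\emph{The exact cost of a cell:} Lemma~\ref{lem:cell} only uses flips of single edges. Determine the expected cost per vertex of large cells.
\end{problem}

\begin{problem}
\emph{Using the gates:} Our reduction ignores the directions of the wires and the functions computed by the gates. Can either be used to improve Theorem~\ref{thm:structure}?
\end{problem}

Any improvement of the coefficient in Lemma~\ref{lem:cell} carries over to all three main theorems, since the proof of Theorem~\ref{thm:cubic} already uses an optimal cut in every cell.

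\end{document}
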